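\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\git}{\mathbin{/\!\!/}}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
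\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\pr}{pr}

\title[Symplectic varieties of self-dual objects]{Symplectic Varieties of Self-Dual Objects in Kuznetsov Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a very general cubic or Gushel--Mukai fourfold and let $v$ be a Mukai vector of square two in its Kuznetsov component. We show that for every $k\geq3$ the Bridgeland moduli space of class $kv$ has a canonical symplectic involution. The normalization of the largest fixed component is an irreducible symplectic variety of dimension $k(k+3)$ with $b_2=23$ and no symplectic resolution, and we compute its lattice and its Fujiki constant. This gives locally complete polarized families in infinitely many deformation classes, none of which contains a moduli space of sheaves on a K3 surface. For a cubic fourfold and $k=3$, the variety compactifies the space of elliptic sextic curves on $Y$.
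\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
The Kuznetsov component $\Ku(Y)$ of a cubic or Gushel--Mukai (GM) fourfold is a K3 category. Its moduli spaces of semistable objects are symplectic varieties, and they depend on twenty parameters, one more than moduli spaces of sheaves on polarized K3 surfaces \cite{BLMS,PPZ22,Sac}. For a cubic fourfold, the spaces of lines, twisted cubics and elliptic quintics all lead to such moduli spaces \cite{BD,LLSvS,LPZ1,LPZ2}. In this way one obtains locally complete families, but every moduli space in them is a deformation of a moduli space of sheaves on a K3 surface.

Further varieties come from symmetries. The Kuznetsov component of a GM threefold is the quotient of a K3 category by an involution, and its moduli spaces map to fixed loci in the moduli spaces of that K3 category \cite{PPZ23}. Ma \cite{Ma} studied their normality and irreducibility by combining a quadratic local model with a deformation from a special fibre. The involution in that setting is antisymplectic, so the fixed loci are Lagrangian.

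Here we follow the same plan for a symplectic involution. It comes from a contravariant functor, and it is present on every deformation of the moduli space. Its fixed locus is again symplectic, has as many moduli as the ambient space, and lies in a different deformation class.

\subsection{Main results}
We say that a symplectic variety is \emph{of type $M_k$} if it is a locally trivial deformation of a moduli space of semistable sheaves on a K3 surface with Mukai vector $kv$, where $v^2=2$ and the polarization is generic. Such a variety has dimension $2k^2+2$. We write $\Aut_0$ for the group of automorphisms that act trivially on $H^2$.

\begin{theorem}\label{thm:main}
Let $k\geq3$, put $n=k(k+3)/2$, and let $M$ be a projective variety of type $M_k$.
\begin{enumerate}
\item The group $\Aut_0(M)$ has order two. The fixed locus of its generator $\iota$ has exactly one irreducible component of dimension $2n$, and all other components are smaller.
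\item The normalization $P$ of this component is an irreducible symplectic variety with terminal singularities. It has no symplectic resolution.
\item Pullback is an isometry of Hodge structures
\[
H^2(M,\ZZ)\xrightarrow{\ \sim\ }H^2(P,\ZZ)\simeq U^{\oplus3}\oplus E_8(-1)^{\oplus2}\oplus\langle-2\rangle ,
\]
and the Fujiki relation of $P$ is
\[
\int_P\alpha^{2n}=2^{(k-1)(k-2)/2}\,\frac{(2n)!}{2^n\,n!}\;q(\alpha)^n .
\]
\item The construction identifies the spaces of locally trivial deformations of $M$ and of $P$. The locally trivial deformation class of $P$ depends only on $k$.
\end{enumerate}
\end{theorem}

Moduli spaces of sheaves on K3 surfaces with Mukai vector of positive square have Fujiki constant $(2n)!/(2^nn!)$ \cite{PR2}. So $P$ is not a locally trivial deformation of any of them.

\begin{corollary}\label{cor:families}
Let $Y$ be a very general cubic or GM fourfold, let $v$ be a Mukai vector of $\Ku(Y)$ with $v^2=2$, and let $P_k(Y)$ be the variety obtained from $M_\sigma(\Ku(Y),kv)$, where $k\geq 3$. Then $P_k(Y)$ has Picard number one and $H^2(P_k(Y),\ZZ)\simeq v^\perp$. It is the very general member of a $20$-dimensional locally complete family of polarized varieties. The polarization has square $6$ in the cubic case and square $2$ in the GM case.
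\end{corollary}

For a cubic fourfold we identify $\iota$ with the duality $E\mapsto\mathrm R\mathcal Hom(E,\cO_Y(-1))[1]$. This leads to a description of $P_k(Y)$ in classical terms.

\begin{theorem}\label{thm:cubic}
Let $Y\subset\PP^5$ be a very general cubic fourfold.
\begin{enumerate}
\item The variety of smooth elliptic sextic curves in $Y$ that span $\PP^5$ is irreducible of dimension $18$, and it is birational to $P_3(Y)$.
\item For $m\geq2$, a general point of $P_{2m}(Y)$ is a sheaf $G$ with an alternating self-duality, such that $G(1)$ is an Ulrich sheaf of rank two on a reduced divisor in $|\cO_Y(m)|$.
\end{enumerate}
\end{theorem}

The spaces of twisted cubics and of elliptic quintics become symplectic only after rationally connected fibres are contracted. The space of elliptic sextics, like that of lines, is birational to a symplectic variety as it stands.

We do not classify the smaller fixed components, and we do not decide whether the largest one is already normal. We also give no description of $P_k(Y)$ by curves for odd $k\geq5$.

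\subsection{Strategy of the proof}
The proof has three steps. First, we describe the involution near a sum of non-isomorphic self-dual stable objects. Formality reduces this to a linear involution of a quadratic cone. For two summands, the fixed locus is a smooth germ times $\CC^{2d}/\pm1$.

Second, we work on a K3 double plane. There $P$ is a compactified family of Prym varieties over the space of plane curves of degree $k$, which gives irreducibility and the Fujiki constant. The cohomology comes from the singularities. By the first step, a hyperk\"ahler fourfold $X$ of $\mathrm{K3}^{[2]}$-type lies in $\Sing(P)$ with trivial normal bundle. It therefore survives in every locally trivial deformation of $P$. This forces $H^2(P)\to H^2(X)$ to be injective, while $H^2(M)\to H^2(X)$ is bijective.

Third, we show that $\Aut_0$ is constant in polarized families and transport the result to every $M$. On a cubic fourfold the involution is unique, so it must be the duality. To prove stability of the object attached to an elliptic sextic, we degenerate the curve to the union of an elliptic quintic and a line.

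\subsection{Related work}
Relative Prym varieties on K3 surfaces with an antisymplectic involution were introduced by Markushevich and Tikhomirov \cite{MT07} and developed by Arbarello, Sacc\`a and Ferretti \cite{ASF}. Brakkee, Camere, Grossi, Pertusi, Sacc\`a and Viktorova \cite{BCGPSV} gave criteria for them to be irreducible symplectic, and obtained examples in infinitely many dimensions. Our special fibre is an instance of their construction. We claim no novelty for Propositions~\ref{prop:component} and~\ref{prop:isv}, and include short proofs for completeness. Carini \cite{Car} studies the same involution and its fixed locus for the anticanonical system of a del Pezzo surface, which for the plane corresponds to $k=3$. What we add is the second cohomology of $P$, the extension of the construction to all varieties of type $M_k$, and the realization on cubic and GM fourfolds.

The ambient spaces were studied by Kaledin, Lehn and Sorger \cite{KLS}, by Perego and Rapagnetta \cite{PR1,PR2}, and for Kuznetsov components by Sacc\`a \cite{Sac}. Hassett and Tschinkel \cite{HT} proved the deformation invariance of $\Aut_0$ for hyperk\"ahler manifolds, and Lemma~\ref{lem:aut} adapts their argument. Holomorphic two-forms on spaces of curves and sheaves on cubic fourfolds go back to de Jong and Starr \cite{dJS} and to Kuznetsov and Markushevich \cite{KM}.

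\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects background on symplectic varieties and moduli spaces. Section~\ref{sec:local} gives the local model, and Section~\ref{sec:plane} treats the double plane. We prove Theorem~\ref{thm:main} in Section~\ref{sec:deform} and Theorem~\ref{thm:cubic} in Section~\ref{sec:cubic}.

\subsection*{Notation and conventions}
\begin{itemize}
\item We work over $\CC$, and $H^2(-,\ZZ)$ is taken modulo torsion.
\item Fixed loci and singular loci carry the reduced structure.
\item $\Def(Z)$ is the space of locally trivial deformations of $Z$.
\item Once a category, a stability condition and a class $v$ with $v^2=2$ are fixed, $M_a$ is the moduli space of semistable objects of class $av$, and $M_a^{\mathrm s}$ is its stable locus. We put $X=M_1$.
\end{itemize}

\section{Symplectic varieties and moduli spaces}\label{sec:prelim}

\subsection{Symplectic varieties}
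A normal compact K\"ahler variety is \emph{symplectic} if its smooth locus has a holomorphic symplectic form that extends to a resolution. It is \emph{primitive symplectic} if moreover $H^1(\cO)=0$ and the form is unique up to scale. It is \emph{irreducible symplectic} if, on every finite quasi-\'etale cover, this form generates the algebra of reflexive forms.

We use the following results of Bakker and Lehn \cite{BL} on a primitive symplectic variety $Z$. The group $H^2(Z,\ZZ)$ has a pure Hodge structure and a nondegenerate quadratic form $q$ satisfying a Fujiki relation. The space $\Def(Z)$ is smooth and carries a universal family of primitive symplectic varieties, in which being a K\"ahler class is an open condition. The period map identifies $\Def(Z)$ with an open subset of the quadric $\{q=0\}$ (local Torelli).

\begin{lemma}\label{lem:restrict}
Let $Z$ be a primitive symplectic variety and let $X\subset Z$ be a compact irreducible hyperk\"ahler manifold of positive dimension. Assume that $\Sing(Z)$ is smooth along $X$ and contains $X$ with trivial normal bundle. Then the restriction $H^2(Z,\QQ)\to H^2(X,\QQ)$ is injective, and it pulls $q_X$ back to a multiple of $q_Z$.
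\end{lemma}

\begin{proof}
By local triviality, the singular loci of the fibres $Z_s$, $s\in\Def(Z)$, form a smooth family near $X$. The normal bundle of $X$ has no $H^1$, because $H^1(X,\cO_X)=0$. By Kodaira's stability theorem \cite{Kod}, $X$ extends to a family of submanifolds $X_s\subset Z_s$. So the kernel $K$ of the restriction is a sub-Hodge structure of $H^2(Z_s,\QQ)$ for all small $s$.

For very general $s$, local Torelli shows that no nonzero rational class is orthogonal to $H^{2,0}(Z_s)$. One of $K$ and $K^\perp$ is orthogonal to $H^{2,0}(Z_s)$, and hence is zero. A K\"ahler class restricts nontrivially to $X$, so $K=0$.

Finally, $H^{2,0}(Z_s)$ maps to $H^{2,0}(X_s)$. Therefore the pullback of $q_X$ vanishes on an open subset of the quadric $\{q_Z=0\}$, and is proportional to $q_Z$.
\end{proof}

\subsection{Moduli spaces}
Let $\cC$ be either the derived category of a K3 surface of Picard number one, with Gieseker stability, or the Kuznetsov component of a very general cubic or GM fourfold, with a stability condition $\sigma$ from \cite{BLMS,PPZ22}. Let $v$ be a Mukai vector of square two, positive in the first case. The stable factors of a semistable object of class $kv$ have classes that are multiples of $v$.

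\begin{theorem}[\cite{KLS,PR1,PR2,Sac}]\label{thm:known}
The space $X=M_1$ is a hyperk\"ahler fourfold of $\mathrm{K3}^{[2]}$-type. For $k\geq3$, the space $M_k$ is a projective irreducible symplectic variety of type $M_k$. It is $\QQ$-factorial and terminal, with smooth locus $M_k^{\mathrm s}$. For $k=1$ and $k\geq3$ there is a Hodge isometry $\theta\colon v^\perp\to H^2(M_k,\ZZ)$, given on algebraic classes by determinant line bundles.
\end{theorem}

For an object $E$, let $\omega$ be the symplectic form on $\Ext^1(E,E)$ given by Serre duality. Let $E=A_1\oplus\dots\oplus A_r$, where the $A_i$ are pairwise non-isomorphic stable objects of the same phase and of classes $a_iv$, with $\sum a_i=k$. Put
\[
W_{ij}=\Ext^1(A_i,A_j),\qquad N=\bigoplus_{i,j}W_{ij},\qquad T=\Aut(E)=(\CC^*)^r .
\]
For $i\neq j$ we have $\dim W_{ij}=2a_ia_j$, and $\omega$ pairs $W_{ij}$ perfectly with $W_{ji}$. The Yoneda square $\mu\colon N\to\CC^r$ has components
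\[
\mu_i(x)=\sum_{j\neq i}\omega(x_{ij},x_{ji}).
\]

\begin{theorem}[\cite{BZ,CPZ,AS}]\label{thm:formal}
The formal miniversal deformation space of $E$ is isomorphic to the completion of $\mu^{-1}(0)$ at $0$. The isomorphism can be chosen $T$-equivariant and equal to the identity on tangent spaces. The formal germ of $M_k$ at $[E]$ is that of $\mu^{-1}(0)\git T$ at $0$.
\end{theorem}

For $r=2$ the quotient is the product of $W_{11}\times W_{22}$ with the cone of traceless tensors of rank at most one in $W_{12}\otimes W_{21}$. This cone has an isolated singularity. So for $k\geq3$, direct sum identifies $M_{k-1}^{\mathrm s}\times X$ with a smooth open subset of $\Sing(M_k)$. For $A\in M_{k-1}$ define
\[
\epsilon_A\colon X\to M_k,\qquad B\mapsto A\oplus B .
\]
These maps are all homotopic, because $M_{k-1}$ is connected. Both $X$ and $M_k$ have $b_2=23$. Applying Lemma~\ref{lem:restrict} with $A$ stable gives the following.

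\begin{corollary}\label{cor:eps}
For $k\geq3$, the map $\epsilon_A^*\colon H^2(M_k,\QQ)\to H^2(X,\QQ)$ is an isomorphism of Hodge structures and preserves the quadratic forms up to scale.
\end{corollary}

\section{The local model at a self-dual object}\label{sec:local}

Let $\DD$ be an exact contravariant equivalence of $\cC$, defined in families and equipped with a biduality isomorphism $\DD^2\simeq\mathrm{id}$. We make two assumptions, which will be checked in Sections~\ref{sec:plane} and~\ref{sec:cubic}.
\begin{enumerate}
\item[(D1)] Every object $B\in X$ satisfies $\DD B\simeq B$.
\item[(D2)] There is an involution $\iota$ of $M_k$ with $\iota[E]=[\DD E]$ whenever $E$ and $\DD E$ both lie in the moduli stack of $M_k$.
\end{enumerate}

An equivalence respects Serre duality up to an automorphism of the identity functor, which here is a scalar. So $\DD$ multiplies $\omega$ by a constant that does not depend on the object. By (D1) the constant is $1$.

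A \emph{form} on $E$ is an isomorphism $\varphi\colon E\to\DD E$ equal to $\pm1$ times its transpose. A self-dual stable object has a form that is unique up to scale, so it has a well-defined \emph{sign}. The sign is constant on $X$, because $X$ is connected.

Let $E=\bigoplus A_i$ be as in Theorem~\ref{thm:formal}, and assume that the $A_i$ are self-dual and all have the same sign. The sum of their forms is a form $\varphi$ on $E$. Together with $\DD$ it defines an involution of the deformation functor of $E$. Its differential is an involution $t$ of $N$ that preserves $\omega$ and exchanges $W_{ij}$ with $W_{ji}$. For $x,x'\in W_{ij}$ we get
\begin{equation}\label{eq:skew}
\omega(x,tx')=\omega(tx,x')=-\omega(x',tx).
\end{equation}
In the same way, $\mu\circ t=-\mu$.

\begin{proposition}\label{prop:local}
In this situation the following hold.
\begin{enumerate}
\item The formal germ of $(M_k,\iota)$ at $[E]$ is isomorphic to that of $(\mu^{-1}(0)\git T,\,t)$ at $0$.
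\item The pair $(E,\varphi)$ has a formal deformation over $N^t$ whose classifying map to the formal germ of $M_k^\iota$ is finite.
\item If $r=2$, the formal germ of $M_k^\iota$ at $[E]$ is that of
\[
W_{11}^t\times W_{22}^t\times(W_{12}/\pm1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The reductive group $T\rtimes\ZZ/2$ acts on the deformation functor of $E$, with $\ZZ/2$ acting on $T$ by inversion. So there is an equivariant miniversal deformation \cite{Rim}. Its base ring $R$ is an equivariant quotient of the ring of formal functions on $N$.

(1) Filter $R^T$ by the powers of the maximal ideal of $R$. By Theorem~\ref{thm:formal}, this filtered ring is the completion of the graded coordinate ring of $\mu^{-1}(0)\git T$. The involution $\iota$ preserves the filtration and induces $t$ on the associated graded ring. Thus $\iota$ and $t$ agree modulo the pro-unipotent group of automorphisms that are trivial on the associated graded ring. Two such involutions are conjugate under that group.

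(2) By Theorem~\ref{thm:formal}, the space of minimal equations of $R$ is identified with the span of the $\mu_i$ by taking initial forms. The involution acts on this span by $-1$. So the equations can be chosen anti-invariant, and then they vanish on $N^t$. The restriction of the equivariant family to $N^t$ carries a form extending $\varphi$.

The invariant functions include the coordinates on the $W_{ii}$ and the entries of the tensors $x_{ij}\otimes x_{ji}$. On $N^t$ we have $x_{ji}=tx_{ij}$, so their only common zero is the origin. This proves finiteness.

(3) Identify $W_{21}$ with $W_{12}$ by $t$. The transversal cone becomes
\[
\{x\otimes x'\in W_{12}\otimes W_{12}\ :\ \omega(x,tx')=0\},
\]
and $t$ exchanges the two factors. The symmetric tensors of rank at most one are the tensors $x\otimes x$. All of them lie in the cone, by \eqref{eq:skew}. They form $W_{12}/\pm1$, and we conclude by (1).
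\end{proof}

\section{The fixed locus on a double plane}\label{sec:plane}

Let $\pi\colon S\to\PP^2$ be a K3 double plane with $\Pic(S)=\ZZ H$, where $H=\pi^*\cO(1)$. Let $j$ be the covering involution. It is the only nontrivial automorphism of $S$. Take $v=(0,H,0)$. Then $M_k$ parametrizes semistable one-dimensional sheaves of Euler characteristic zero, and the support map $h\colon M_k\to|kH|$ is a Lagrangian fibration. Define
\[
\DD F=j^*\mathrm R\mathcal Hom(F,\cO_S)[1].
\]
On pure one-dimensional sheaves this is $j^*\mathcal Ext^1(F,\cO_S)$. It preserves semistability and induces an involution $\iota$ of every $M_k$, so (D2) holds. A line bundle $L$ of degree one on a smooth curve $C\in|H|$ satisfies $L\otimes j^*L\simeq K_C$. So $\iota$ is the identity on $X$, and (D1) holds.

\subsection{Irreducibility}
Put $n=k(k+3)/2$. The fixed locus of $j$ in $|kH|$ consists of $\PP^n=\pi^*|\cO(k)|$ and, for $k\geq3$, a linear space of dimension $k(k-3)/2$.

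\begin{proposition}\label{prop:component}
For $k\geq1$, the fixed locus $M_k^\iota$ has exactly one component $\overline P_k$ of dimension $2n$, and all other components are smaller. For $k\geq3$, the strictly semistable locus has codimension at least four in $\overline P_k$.
\end{proposition}

\begin{proof}
Stratify $M_k$ by the classes and multiplicities of the stable factors. Each stratum is the quotient of an open subset of a product $\prod M_{a_i}^{\mathrm s}$ by a free permutation action. The sum of the symplectic forms descends to the stratum and is preserved by $\iota$. The fibres of $h$ are isotropic for it. The fixed locus of $\iota$ in a stratum is therefore smooth and symplectic, and each of its components $Z$ satisfies
\begin{equation}\label{eq:dim}
\dim Z\leq2\dim h(Z).
\end{equation}
So a component of $M_k^\iota$ that does not dominate $\PP^n$ has dimension less than $2n$.

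Let $C=\pi^{-1}(C')$ be a smooth member of $\PP^n$. The fixed locus in the fibre over $C$ is
\[
\{L\in\Pic^{k^2}(C)\ :\ L\otimes j^*L\simeq K_C\}.
\]
The cover $C\to C'$ is ramified and $K_C=\pi^*\cO_{C'}(k)$. So this set is the fibre of the norm map over $\cO_{C'}(k)$. It is a torsor under the Prym variety, which is connected of dimension
\[
k^2+1-\tfrac12(k-1)(k-2)=n.
\]
This proves the first claim.

A strictly semistable sheaf has non-integral support. If $\pi^{-1}(C')$ is not integral, then either $C'$ is not integral, or $k$ is even and $\pi^{-1}(C')=D+j(D)$ with $D\in|\frac k2H|$. Curves of the first kind have codimension $k-1\geq2$ in $\PP^n$. Those of the second kind form a set of dimension at most $k^2/4+1\leq n-2$. The second claim now follows from \eqref{eq:dim}.
\end{proof}

From now on $k\geq3$, and $P$ is the normalization of $\overline P_k$. It is smooth and symplectic over the stable locus, whose complement has codimension at least four. So the form extends to a resolution \cite{Fle}, and $P$ is a symplectic variety with terminal singularities \cite{Nam}.

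\begin{proposition}\label{prop:isv}
The variety $P$ is irreducible symplectic.
\end{proposition}

\begin{proof}
Let $\mathbb V$ be the local system with fibres $H^1(C,\CC)^-$ on the locus of smooth curves in $\PP^n$. It is semisimple. It has no invariants, because the total space of the family of curves is a projective bundle over $S$ and so has $H^1=0$.

Embed $\PP^2$ by $\cO(k)$. Up to a shift, $\mathbb V$ is the generic part of the Radon transform of the simple perverse sheaf $(\pi_*\CC_S)^-[2]$. The Radon transform preserves simplicity modulo constant sheaves \cite{Bry}, so $\mathbb V$ is irreducible.

The monodromy group is generated by loops around general points of the discriminant. There $C$ is nodal, so these loops act unipotently. Hence the Zariski closure of the monodromy group is connected, and every subgroup of finite index acts irreducibly. It follows that the very general fibre of $P\to\PP^n$ is a simple abelian variety, and that the fibration is not isotrivial.

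By the decomposition theorem \cite{HP}, $P$ has a quasi-\'etale cover $P'=Z_0\times Z_1\times\dots\times Z_s$, where $Z_0$ is an abelian variety and the other factors are irreducible symplectic. There are no Calabi--Yau factors, since $P'$ is symplectic. We have $H^1(Z_i,\cO)=0$ for $i\geq1$, so the pullback of $\cO_{\PP^n}(1)$ is an exterior product of semiample line bundles. A connected component of a general fibre of $P'\to\PP^n$ is therefore a product of subvarieties $F_i\subset Z_i$. It is Lagrangian, so $\dim F_i=\frac12\dim Z_i$ for every $i$.

This product is an \'etale cover of a fibre of $P\to\PP^n$, which we may take to be a simple abelian variety. So only one factor $Z_i$ has positive dimension. It is not $Z_0$, because the fibration is not isotrivial. Thus $P'$ is irreducible symplectic. Every quasi-\'etale cover of $P$ is dominated by one of $P'$, so $P$ is irreducible symplectic as well.
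\end{proof}

\subsection{Singularities and cohomology}

\begin{lemma}\label{lem:sign}
All self-dual line bundles on smooth curves $\pi^{-1}(C')$ have the same sign, whatever the degree of $C'$.
\end{lemma}

\begin{proof}
A form on a line bundle $L$ on $C=\pi^{-1}(C')$ is an isomorphism $L\otimes j^*L\to\cO_C(C)$. Up to a universal sign, its transpose is obtained by applying $j^*$ and using the natural linearization of $\cO_S(C)$. This line bundle is pulled back from $\PP^2$, so the linearization is trivial over the fixed points of $j$. At such a point of $C$ the form is a bilinear form on a one-dimensional space, and is therefore symmetric.
\end{proof}

Fix a general point $A\in\overline P_{k-1}$. By Lemma~\ref{lem:sign}, $A$ has the same sign as every $B\in X$. By Proposition~\ref{prop:local}(3), the germ of $M_k^\iota$ at each point $A\oplus B$ is
\begin{equation}\label{eq:germ}
\CC^{(k-1)(k+2)}\times\CC^4\times(\CC^{2k-2}/\pm1).
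\end{equation}
This germ is normal of dimension $k(k+3)$. So it is the germ of $\overline P_k$, and also of $P$.

We draw two conclusions. Since $2k-2\geq4$, the germ \eqref{eq:germ} is singular, terminal and $\QQ$-factorial, so $P$ has no symplectic resolution. Moreover, $\epsilon_A$ factors through an embedding $X\subset P$. Near $X$, the singular locus of $P$ is an open subset of $\overline P_{k-1}\times X$. So Lemma~\ref{lem:restrict} applies to $X\subset P$.

\begin{proposition}\label{prop:h2}
The pullback maps $H^2(M_k,\ZZ)\to H^2(P,\ZZ)\to H^2(X,\ZZ)$ are Hodge isometries. The Fujiki relation of $P$ is the one stated in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
We have $v^\perp=U\oplus T_S$, where $U=H^0(S,\ZZ)\oplus H^4(S,\ZZ)$ and $T_S$ is the transcendental lattice of $S$. Use $\theta$ to regard $\epsilon_A^*$ as an endomorphism of $v^\perp\otimes\QQ$. Adding the constant summand $A$ to a family does not change its determinant line bundles, so $\epsilon_A^*$ is the identity on $U$. By Corollary~\ref{cor:eps} it is then a Hodge isometry. The rank of $T_S$ is $21$, which is odd, so its only rational Hodge isometries are $\pm1$. Hence $\epsilon_A^*$ is an isometry over $\ZZ$.

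By Lemma~\ref{lem:restrict}, the map $H^2(P,\ZZ)\to H^2(X,\ZZ)$ is injective and preserves the forms up to scale. Its composite with $H^2(M_k,\ZZ)\to H^2(P,\ZZ)$ is $\epsilon_A^*$. So both maps are bijective, and they are isometries for the primitive integral forms.

Write the Fujiki constant of $P$ as $c\cdot(2n)!/(2^nn!)$. The lattice $\theta(U)$ has an isotropic basis $f,\vartheta$ with $q(f,\vartheta)=1$, where $f=h^*\cO(1)$ and $\vartheta$ restricts to the principal polarization on each Jacobian. The Fujiki relation gives $\int_Pf^n\vartheta^n=c\cdot n!$. On the Prym variety of a ramified double cover of a curve of genus $g$, the principal polarization of the Jacobian induces a polarization of type $(1,\dots,1,2,\dots,2)$ with $g$ twos. Hence $c=2^g$, where $g=(k-1)(k-2)/2$.
\end{proof}

\subsection{Uniqueness of the involution}

\begin{proposition}\label{prop:unique}
We have $\Aut_0(M_k)=\{1,\iota\}$, and $\iota\neq1$.
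\end{proposition}

\begin{proof}
The involution $\iota$ fixes $\epsilon_A(X)$ pointwise, so it lies in $\Aut_0(M_k)$ by Corollary~\ref{cor:eps}. It is nontrivial because $j$ acts nontrivially on $|kH|$.

Let $\gamma\in\Aut_0(M_k)$. It preserves an ample class, so it has finite order. It also preserves $f$, so it induces a linear automorphism of $|kH|$. This automorphism preserves the divisor over which the fibre of $h$ is not an abelian variety. Since $kH$ is very ample, that divisor is the dual variety of $S$. By biduality, the automorphism of $|kH|$ comes from an automorphism of $S$. After replacing $\gamma$ by $\gamma\iota$ if necessary, we may assume that it acts trivially on $|kH|$.

The symplectic form identifies the tangent bundle of a smooth fibre with the pullback of the cotangent bundle of the base. As $\gamma$ preserves the form, it acts on each smooth fibre by a translation. This translation is a torsion point of the Jacobian and is invariant under monodromy. So it is given by an invariant class $x\in H_1(C,\ZZ/d)$ for some $d$.

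The vanishing cycles are primitive, so the Picard--Lefschetz formula shows that $x$ is orthogonal to all of them. They generate $H_1(C,\ZZ)$, because $H_1(S,\ZZ)=0$. Hence $x=0$ and $\gamma=1$.
\end{proof}

\section{Deformation to a general member}\label{sec:deform}

\subsection{Two deformation lemmas}
By a \emph{polarized family} we mean a locally trivial family over a connected manifold, together with a relatively ample line bundle.

\begin{lemma}\label{lem:aut}
Let $M$ be of type $M_k$. Every element of $\Aut_0(M)$ extends to a fibrewise automorphism of the universal family over $\Def(M)$. In a polarized family, the groups $\Aut_0$ of the fibres form a local system.
\end{lemma}

\begin{proof}
An automorphism of $M$ acts on the universal deformation. If it is trivial on $H^2$, then it is trivial on $\Def(M)$ by local Torelli. This proves the first claim.

The moduli functor of polarized varieties with canonical singularities and trivial canonical bundle is separated \cite[Chapter~8]{Vie}. So the polarized automorphism groups of the fibres form a finite unramified group space over the base. Acting trivially on $H^2$ is an open and closed condition on it. By the first claim, the resulting subgroup space has a local section through every point. It is therefore a covering of the base.
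\end{proof}

\begin{lemma}\label{lem:chain}
Any two projective varieties of type $M_k$ are joined by a chain of polarized families.
\end{lemma}

\begin{proof}
Call two projective varieties \emph{linked} if they are joined by such a chain. Let $Z$ be of type $M_k$, not necessarily projective, and let $\kappa,\kappa'$ be non-proportional K\"ahler classes on $Z$. For a real class $a$, let $D_a\subset\Def(Z)$ be the locus where $a$ has type $(1,1)$.

By local Torelli, $D_\kappa$ and $D_{\kappa'}$ are smooth hypersurfaces that meet transversally at the origin. After shrinking $\Def(Z)$, the following holds for all rational classes $a$ near $\kappa$ and $a'$ near $\kappa'$. The hypersurfaces $D_a$ and $D_{a'}$ are smooth and connected, they meet, and $a$ and $a'$ are ample along $D_a$ and $D_{a'}$ respectively. So all fibres over all of these hypersurfaces are linked.

This attaches to $Z$ a linkage class that does not depend on $\kappa$. The class is unchanged under small deformations of $Z$, because $\kappa$ deforms to a nearby K\"ahler class. So it is the same for all $Z$ of type $M_k$. If $Z$ is projective, we may take $\kappa$ ample, and then the class contains $Z$.
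\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Statements (1)--(3) hold on the double plane by Section~\ref{sec:plane}. By Lemma~\ref{lem:chain}, it suffices to show that they pass from one fibre to all fibres of a polarized family over a disc.

By Lemma~\ref{lem:aut}, every fibre has $\Aut_0\simeq\ZZ/2$, and the generators form an involution of the family. By local triviality, the coordinate vector field of the disc lifts locally to the total space. We may average a lift to make it invariant, and its flow is then an equivariant local trivialization. Hence the fixed loci form a locally trivial family. So do the normalizations $P_s$ of their largest components. This proves (1).

The symplectic form of the ambient fibre restricts to a symplectic form on $P_s$ outside a subset of codimension at least four. The singularities of $P_s$, including \eqref{eq:germ}, do not depend on $s$. A locally trivial family is topologically trivial, compatibly with the singular loci, so quasi-\'etale covers extend over the disc. On these covers the numbers $h^0(\Omega^{[p]})=h^p(\cO)$ are constant, because the singularities are rational. This proves (2).

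The pullback on $H^2$ is a morphism of Hodge structures, and the rest of (3) is topological. So (3) holds on every fibre.

For (4), extend $\iota$ over $\Def(M)$ by Lemma~\ref{lem:aut}. As above we obtain a locally trivial deformation of $P$, and hence a map $\Def(M)\to\Def(P)$. By (3) it commutes with the period maps, so it is an isomorphism by local Torelli. The last assertion follows from Lemma~\ref{lem:chain}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
Theorems~\ref{thm:known} and~\ref{thm:main} give $H^2(P_k(Y),\ZZ)\simeq v^\perp$. The algebraic Mukai lattice of $\Ku(Y)$ is $A_2$ in the cubic case and $A_1^{\oplus2}$ in the GM case. The orthogonal complement of $v$ in it is generated by a class of square $6$ or $2$ respectively. The periods of $Y$ fill an open subset of the corresponding $20$-dimensional domain, and we conclude by local Torelli.
\end{proof}

\begin{remark}
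Smaller fixed components do occur. For $k=3$, the ramification curve of $\pi$ is an isolated fixed point of $j$ in $|3H|$. It has genus $10$, and the fixed points of $\iota$ above it are its theta characteristics. So $\iota$ has at least $2^{20}$ isolated fixed points on every projective variety of type $M_3$.
\end{remark}

\section{Curves and sheaves on a cubic fourfold}\label{sec:cubic}

Let $Y$ be a very general cubic fourfold. Recall that
\[
\Ku(Y)=\{E\in\Db(Y)\ :\ \RG(E(-i))=0\text{ for }i=0,1,2\}.
\]
Let $\pr$ be the right adjoint of the inclusion of $\Ku(Y)$. By Serre duality it kills $\cO_Y(-1)$, $\cO_Y(-2)$ and $\cO_Y(-3)$. Put
\[
\DD E=\mathrm R\mathcal Hom(E,\cO_Y(-1))[1].
\]
Up to a shift, $\RG((\DD E)(-i))$ is dual to $\RG(E(i-2))$. So $\DD$ preserves $\Ku(Y)$.

\subsection{Self-dual objects}
Let $C\subset Y$ be a smooth connected curve with $K_C\simeq\cO_C(2e-2)$. Then
\[
\Ext^2(\cI_C(e),\cO_Y(-e-1))\simeq H^0(C,K_C(2-2e))\simeq\CC .
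\]
So there is a unique object $F_C$ that fits into a nonsplit triangle
\begin{equation}\label{eq:FC}
\cO_Y(-e-1)[1]\to F_C\to\cI_C(e).
\end{equation}
We use this for lines, where $e=0$, and for elliptic sextics spanning $\PP^5$, where $e=1$.

\begin{lemma}\label{lem:FC}
In both cases $\DD F_C\simeq F_C$, the object $F_C$ lies in $\Ku(Y)$, and $F_C\simeq\pr(\cI_C(e))$.
\end{lemma}

\begin{proof}
The complex $\DD(\cI_C(e))$ has two cohomology sheaves, $\cO_Y(-e-1)$ in degree $-1$ and $\cO_C(e)$ in degree $1$. In the dual of \eqref{eq:FC}, the connecting map $\cO_Y(e)\to\cO_C(e)$ is given by the extension class, so it is surjective. Hence $\DD F_C$ has the same cohomology sheaves as $F_C$. It is not their direct sum, since otherwise $F_C$ would have cohomology in degree $1$. So $\DD F_C\simeq F_C$.

In both cases $\RG(\cI_C(e))=0$ and $\RG(\cO_Y(-e-1))=0$. This gives $\RG(F_C)=0$, and $\RG(F_C(-2))=0$ follows by self-duality. The only groups that contribute to $\RG(F_C(-1))$ are
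\[
H^2(\cI_C(e-1))\quad\text{and}\quad H^4(\cO_Y(-e-2)).
\]
Both vanish for a line. For a sextic both are one-dimensional, and the connecting map between them is Serre dual to the extension class, so it is an isomorphism. Thus $F_C\in\Ku(Y)$. Applying $\pr$ to \eqref{eq:FC} gives the last claim.
\end{proof}

Let $V\subset Y$ be a smooth hyperplane section and let $\Gamma\subset V$ be a smooth elliptic quintic that spans the hyperplane. Such curves form a family of dimension $10$ in $V$. Each of them defines a stable bundle $\cE$ of rank two and trivial determinant by an extension
\begin{equation}\label{eq:instanton}
0\to\cO_V(-1)\to\cE\to\cI_{\Gamma/V}(1)\to0;
\end{equation}
see \cite{MT01}. We regard $\cE$ as a sheaf on $Y$. It lies in $\Ku(Y)$, and its determinant gives an alternating form $\cE\to\DD\cE$.

Let $v$ be the class of $F_\ell$ for a line $\ell$. All classes of square two are related by autoequivalences that preserve stability, so this choice loses no generality.

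\begin{theorem}[\cite{LPZ1,LPZ2}]\label{thm:LPZ}
The objects $F_\ell$ are $\sigma$-stable, and they identify $M_1$ with the variety of lines on $Y$. The sheaves $\cE$ are $\sigma$-stable of class $2v$, and they form an open subset of $M_2^{\mathrm s}$.
\end{theorem}

These objects have the same phase. Indeed, the phases differ by an even integer, and for $\ell\not\subset V$ the triangle \eqref{eq:FC} shows that $\Ext^i(F_\ell,\cE)$ is nonzero for exactly one odd $i$, namely $i=1$. We always take the moduli spaces $M_k$ in this phase. Lemma~\ref{lem:FC} gives (D1).

\begin{proposition}\label{prop:duality}
For $k\geq3$, the functor $\DD$ satisfies \textup{(D2)}, and the resulting involution generates $\Aut_0(M_k)$.
\end{proposition}

\begin{proof}
The moduli stack of semistable objects of class $kv$ is irreducible. This follows from the irreducibility of $M_k$, from formality \cite{CPZ}, and from the irreducibility of the moment map fibres that serve as local models \cite{CB}. The objects whose duals lie in the stack form an open substack. It contains $E=F_{\ell_1}\oplus\dots\oplus F_{\ell_k}$ for any lines $\ell_i$. So $\DD$ induces a birational involution of $M_k$.

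The variety $M_k$ is terminal with trivial canonical class, so this involution is an isomorphism in codimension one. It is also $\QQ$-factorial of Picard number one, so the involution is regular. It agrees with $\DD$ on the whole open substack, by irreducibility. This proves (D2).

Take $A=F_{\ell_1}\oplus\dots\oplus F_{\ell_{k-1}}$. The involution fixes $\epsilon_A(X)$ pointwise, so it lies in $\Aut_0(M_k)$ by Corollary~\ref{cor:eps}.

It remains to see that it is nontrivial. Apply Proposition~\ref{prop:local}(1) to $E$ with distinct lines. Choose $x\in N$ whose nonzero components are exactly $x_{12},x_{23},\dots,x_{k1}$. Since $k\geq3$, we have $\mu(x)=0$. A product of linear forms on $W_{12},W_{23},\dots,W_{k1}$ is $T$-invariant. It can be chosen nonzero at $x$, and it vanishes at $tx$. So $t$ acts nontrivially on $\mu^{-1}(0)\git T$.
\end{proof}

\subsection{Elliptic sextics}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}(1)]
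Let $\Gamma\subset V$ be as above, and let $\ell\not\subset V$ be a line of $Y$ that meets $\Gamma$. Call $C_0=\Gamma\cup\ell$ a \emph{broken sextic}. It is a nodal curve of degree $6$ and arithmetic genus $1$, and it spans $\PP^5$.

Every component of the Hilbert scheme of $Y$ through $C_0$ has dimension at least $\chi(N_{C_0/Y})=18$. The quintics $\Gamma$ depend on $5+10$ parameters, and the lines meeting a given $\Gamma$ depend on $2$. So broken sextics depend on $17$ parameters. Every singular curve near $C_0$ is a broken sextic. Hence $C_0$ is a limit of smooth elliptic sextics that span $\PP^5$.

Let $\cH$ be the variety of all such smooth curves in $Y$. Elliptic normal sextics in $\PP^5$ form an irreducible family and are projectively normal. So the variety of pairs formed by such a curve and a cubic containing it is irreducible. As $Y$ is very general, the components of $\cH$ are conjugate under monodromy. Each of them therefore has dimension at least $18$ and has a broken sextic in its closure.

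The scheme-theoretic intersection $C_0\cap V$ is $\Gamma$. Multiplication by the equation of $V$ gives an exact sequence
\[
0\to\cI_\ell\to\cI_{C_0}(1)\to\cI_{\Gamma/V}(1)\to0 .
\]
The functor $\pr$ kills $\cO_V(-1)$. By Lemma~\ref{lem:FC} and \eqref{eq:instanton} we obtain a triangle
\[
F_\ell\to\pr(\cI_{C_0}(1))\to\cE .
\]
So $\pr(\cI_{C_0}(1))$ is semistable of class $3v$. Semistability is open, so $F_C=\pr(\cI_C(1))$ is semistable for a general curve $C$ in any component of $\cH$.

Suppose that such an $F_C$ is not stable. Then it has a subobject or a quotient of class $v$. By Theorem~\ref{thm:LPZ} and self-duality, there is a nonzero map $F_{\ell'}\to F_C$ for some line $\ell'$. On the other hand, adjunction gives
\[
\Hom(F_{\ell'},F_C)=\Hom(F_{\ell'},\cI_C(1))=\Hom(\cI_{\ell'},\cI_C(1)).
\]
An element of the last group is a linear form that vanishes on $C$, so it is zero. Hence $F_C$ is stable.

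By Lemma~\ref{lem:FC} and Proposition~\ref{prop:duality}, the rule $C\mapsto[F_C]$ maps a dense open subset of $\cH$ to $M_3^\iota$. This map is injective, because the cohomology sheaf of $F_C$ in degree zero is $\cI_C(1)$. By Theorem~\ref{thm:main}(1), every component of $\cH$ has dimension exactly $18$ and dominates the unique $18$-dimensional fixed component. Injectivity now shows that $\cH$ has only one component, and that it is birational to $P_3(Y)$.
\end{proof}

\subsection{Ulrich sheaves}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}(2)]
Let $k=2m$ and $E=\cE_1\oplus\dots\oplus\cE_m$, where the $\cE_i$ are bundles as in \eqref{eq:instanton} on distinct smooth hyperplane sections. Let $\varphi$ be the sum of their alternating forms.

By Theorem~\ref{thm:LPZ}, every small deformation of $\cE_i$ is self-dual. So $t$ is the identity on the $10$-dimensional space $W_{ii}$. For $i\neq j$ we have $\dim W_{ij}=8$. Hence
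\[
\dim N^t=10m+8\binom m2=k(k+3).
\]
By Proposition~\ref{prop:local}(2) and Theorem~\ref{thm:main}(1), a general point of $P_k(Y)$ is represented by a pair $(G,\psi)$ in any prescribed open neighbourhood of $(E,\varphi)$ in the stack of objects with a form.

In particular, we may assume that $G$ is a Cohen--Macaulay sheaf of dimension three and that $\psi$ is alternating. The condition $G\in\Ku(Y)$ says exactly that $G(1)$ is an Ulrich sheaf. A module of finite length over a discrete valuation ring has even length if it carries a nondegenerate alternating form. So the Fitting support of $G$ is $2D$ for some $D\in|\cO_Y(m)|$. For $G=E$ the divisor $D$ is a union of distinct hyperplane sections, so $D$ is reduced for general $G$.

At a generic point of $D$, the sheaf $G$ then has length two. It is not cyclic there, because a nonzero cyclic module has no nondegenerate alternating form. Hence $G$ is a sheaf of rank two on $D$.
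\end{proof}

\end{document}
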